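\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\def\ee{\varepsilon}
\def\R{\mathbb{R}}
\def\PP{\mathbb{P}}
\def\cA{\mathcal{A}}
\def\cG{\mathcal{G}}
\def\cR{\mathcal{R}}
\def\cZ{\mathcal{Z}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{On selecting a curvature flow from a self-intersecting curve via small noise.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A crossing is a point at which a planar curve meets itself.
Motion by curvature from a crossing is not unique, because the four arcs that meet there can be reconnected in two ways.
It has long been proposed to select a solution by adding white noise of amplitude $\ee$ to the normal velocity and letting $\ee \to 0$,
but the limit has been known only for circles in tangential contact.
Here the limit is determined, for all time, for any finite union of closed curves with finitely many double points.
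At each crossing the acute corners are rounded off with probability tending to one.
Right-angled crossings are decided by a single fair coin that is common to all of them.
In general the limit is neither the innermost nor the outermost flow.
We also find the sharp threshold, in terms of $\ee^2 \log\log(1/\rho)$,
at which the noise overrules a reconnection made in advance at the length scale $\rho$.
\end{abstract}

\section{Introduction}
\label{sec:INTRO}

Motion by curvature is the basic model for an interface between two phases.
An embedded closed curve moves in a unique way until it shrinks to a point \cite{GaHa86,Gr87}.
The level set method \cite{EvSp91,ChGi91} extends the motion to singular curves,
but the evolving set may then acquire an interior.
This is called {\em fattening}, and it signals a loss of uniqueness \cite{Il26}.
The standard example is a figure eight \cite{EvSp91}.
Its two lobes may pull apart, or a neck may open between them,
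and the level set solution fills the region between these two motions.
A curve with $n$ crossings has $2^n$ continuations of this kind.

Simpson \cite{Si13} treated a comparable ambiguity at a two-fold of a discontinuous vector field.
His method is to perturb the system, to rescale about the singular point
so as to isolate the problem that decides between the outgoing trajectories,
and then to let the perturbation vanish.
The outcome is a probability for each trajectory, which in special cases can be evaluated by symmetry.
In this paper we apply the method to crossings.
We take the normal velocity to be
\begin{equation}
V = -\kappa + \ee \dot{W}(t) \;,
\label{eq:law}
\end{equation}
where $\kappa$ is the curvature and $W$ is a standard Brownian motion,
and ask which continuation is obtained as $\ee \to 0$.

The rescaling behaves differently in the two problems.
At a two-fold it removes $\ee$.
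At a crossing a rounded corner recedes like $\sqrt{t}$, while $\ee W(t)$ is of order $\ee \sqrt{t}$, so $\ee$ survives.
In the variable $\log t$ we are left with a weakly perturbed bistable system that has already been running for an infinite time.
Its state is decided by rare events, which close the gap between two rounded corners and force the other reconnection.
Obtuse corners recede more slowly than acute ones, so the gap between them is the cheaper one to close.
From this we prove that the noise rounds off the acute corners at every crossing,
and that at right angles each choice has probability $\frac{1}{2}$ (Theorem \ref{th:main}).
We also locate the doubly exponentially small scale on which the choice is made (Theorem \ref{th:threshold}).

Selection by noise goes back, for ODEs, at least to \cite{BaBa82}, and it can fail \cite{GaGi26}.
For (\ref{eq:law}) the closest results are those of Dirr, Luckhaus and Novaga \cite{DiLu01} and Souganidis and Yip \cite{SoYi04}.
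In \cite{DiLu01} two circles are driven into contact with zero velocity,
and the zero-noise limit is shown to select the upper and lower barrier solutions.
By \cite{SoYi04}, see also \cite[\S1]{So18}, the flow from two touching circles converges to the maximal solution.
In these examples the gap between the circles opens much more slowly than $\sqrt{t}$, so that noise of any amplitude is able to close it.
This is no longer so at a transversal crossing,
and to our knowledge the limit there was not known for any angle.
Numerical experiments are reported in \cite{KaKh01}.
Later work on stochastic curvature flow has mostly concerned existence theory and sharp interface limits,
see for instance \cite{HoRo14,LiSo19,XuZh26}.
Our comparison of transition costs follows the metastability theory of Freidlin and Wentzell \cite{FrWe12}.

In \S\ref{sec:CURVE} we formulate the problem and state the theorems.
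The flow of a single wedge, which serves as a barrier, is studied in \S\ref{sec:WEDGE}.
Acute angles are treated in \S\ref{sec:ACUTE} and right angles in \S\ref{sec:RIGHT},
and these local results are assembled in \S\ref{sec:LIMIT}.
We conclude in \S\ref{sec:CONC}. Several proofs are placed in appendices.

\section{A planar curve with crossings}
\label{sec:CURVE}
\setcounter{equation}{0}

\subsection{The level set formulation}

A {\em path} is a continuous function $h : [0,\infty) \to \R$ with $h(0) = 0$. We write
\[
\|h\|_t = \max_{[0,t]} |h| \;, \qquad
h^{(s)}(t) = \frac{h(st)}{\sqrt{s}} \;, \qquad
I(h) = \frac{1}{2} \int \dot{h}^2 \,dt \;,
\]
where the integral is over the time interval in use, and $I = \infty$ if $h$ is not absolutely continuous.
The level set form of $V = -\kappa + \dot{h}$ is
\begin{equation}
u_t = |Du| \,{\rm div} \frac{Du}{|Du|} + \dot{h} |Du| \;, \qquad u(\cdot,0) = u_0 \;.
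\label{eq:pde}
\end{equation}
For smooth $h$ and Lipschitz $u_0$ there is a unique viscosity solution $u(\cdot,t) = S^h_t u_0$ of at most linear growth \cite{EvSp91,ChGi91,GiGo91}.
For a general path the solution is the limit of the solutions for smooth approximations of $h$.
This is the pathwise solution of Lions and Souganidis \cite{LiSo98,LiSo19}, and (\ref{eq:law}) is the case $h = \ee W$.
We call a point {\em black} at time $t$ if $u > 0$ there and {\em white} if $u < 0$, and we put $E(t) = \{ u(\cdot,t) \ge 0 \}$.

The following facts are standard for smooth $h$ \cite{GiGo91,Gi06} and pass to the limit.
The solution operator has the semigroup property, does not increase Lipschitz constants,
and commutes with isometries and with nondecreasing Lipschitz relabellings of $u$.
Parabolic rescaling by the length $\sqrt{s}$ replaces $h$ by $h^{(s)}$.
Exchanging the colours, $u \mapsto -u$, replaces $h$ by $-h$.
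Finally, for any open set $\Omega$, two solutions with the same path that are ordered on the parabolic boundary
of $\Omega \times (s,t]$ are ordered throughout.

We use five consequences, which are derived in Appendix \ref{sec:FACTS}.
Here $(u \oplus r)(x)$ denotes the maximum of $u$ over the closed disc of radius $r$ about $x$.
\begin{itemize}
\item[(P1)]
Let $u$ and $v$ be solutions with the same path, and let $\Omega$ be bounded.
If $u \ge 0$ implies $v > 0$ on the parabolic boundary of $\Omega \times (s,t]$, then it does so on $\overline{\Omega} \times [s,t]$.
\item[(P2)]
If $r \ge 0$ and $k$ is a path with $r + k \ge 0$ on $[0,t]$, then
$(S^h_t u_0) \oplus (r + k(t)) \le S^{h+k}_t (u_0 \oplus r)$.
\item[(P3)]
$|S^{h+k}_t u_0 - S^h_t u_0| \le {\rm Lip}(u_0) \|k\|_t$.
\item[(P4)]
$u(x,t)$ lies between the minimum and the maximum of $u(\cdot,s)$ over the closed disc about $x$ of radius
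$\sqrt{2(t-s)} + \max_{[s,t]} |h - h(s)|$.
\item[(P5)]
If $u_0$ is even in $x_1$ and nonincreasing in $|x_1|$, then $u(x_1,x_2,t) \le u(0,x_2,t)$.
\end{itemize}

\subsection{Resolved flows}

Let $\Gamma$ be a finite union of closed, immersed, $C^2$ curves.
We assume that $\Gamma$ meets itself at finitely many points $p_1,\ldots,p_n$, and that exactly two branches pass through each.
We call these points crossings, and allow them to be tangential.
Colour the components of $\R^2 \setminus \Gamma$ as a chessboard, with the unbounded component white.
Let $u_0$ be the signed distance to $\Gamma$ that is positive on black, and let $E = \{ u_0 \ge 0 \}$.
Two black and two white sectors meet at $p_i$. We denote the angle of the black sectors by $\alpha_i \in [0,\pi]$.

A {\em resolution} is a vector $\sigma \in \{+,-\}^n$.
The sign $\sigma_i = +$ means that the black sectors at $p_i$ are joined,
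and $\sigma_i = -$ means that they are separated, so that their corners are rounded off.
To define the corresponding flow, draw a short arc $\gamma_i$ through $p_i$
that otherwise lies in the two black sectors if $\sigma_i = +$, and in the two white sectors if $\sigma_i = -$.
Unless these sectors are cusps, we take $\gamma_i$ to be a segment of their bisector.
Let $U$ be a thin, open, regular neighbourhood of $\Gamma$ that each $\gamma_i$ traverses once.
Let $K^+$ consist of the black points outside $U$ and the arcs with $\sigma_i = +$.
Define $K^-$ likewise from the white points and the remaining arcs.

A compact smooth domain $D$ is {\em admissible} if it contains $K^+$ in its interior and is disjoint from $K^-$.
We write $D(t)$ for its classical evolution by curvature, in which a boundary curve is discarded when it has shrunk to a point.
Area is denoted by $|\cdot|$.

\begin{lemma}
For each $\sigma$ there are sets $F^\sigma(t)$, $t \ge 0$, continuous in $L^1$ and with $F^\sigma(0) = E$, such that
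$|D(t) \triangle F^\sigma(t)| \le |U|$ for all $U$, all admissible $D$ and all $t$.
For small $t$,
\begin{equation}
|F^\sigma(t)| = |E| - 2 \pi t \left( \chi(E) + \# \{ i : \sigma_i = - \} \right) ,
\label{eq:area}
\end{equation}
where $\chi$ is the Euler characteristic.
\label{le:resolved}
\end{lemma}

This is proved in Appendix \ref{sec:RESOLVED}.
The two constant resolutions give the outermost and innermost flows,
and by (\ref{eq:area}) every other resolution gives a flow different from both.

\subsection{The selected flow}

We measure the distance from the solution of (\ref{eq:pde}) with $h = \ee W$ to a resolved flow by
\[
d_T(\sigma) = \sup_{0 \le t \le T} \Big( \big| \{ u(\cdot,t) \ge 0 \} \setminus F^\sigma(t) \big|
+ \big| F^\sigma(t) \setminus \{ u(\cdot,t) > 0 \} \big| \Big) \;.
\]
This quantity also bounds the area of the zero level set.
Define two resolutions, $\sigma^+$ and $\sigma^-$, by
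\begin{equation}
\sigma^\pm_i = \left\{ \begin{array}{ll}
- \;, & \alpha_i < \frac{\pi}{2} \\
\pm \;, & \alpha_i = \frac{\pi}{2} \\
+ \;, & \alpha_i > \frac{\pi}{2}
\end{array} \right. \;.
\label{eq:rule}
\end{equation}

\begin{theorem}
Let $T > 0$. If no $\alpha_i$ equals $\frac{\pi}{2}$, so that $\sigma^+ = \sigma^-$, then $d_T(\sigma^+) \to 0$ in probability as $\ee \to 0$.
Otherwise, for all sufficiently small $\delta > 0$,
\[
\lim_{\ee \to 0} \PP \left[ d_T(\sigma^+) < \delta \right] =
\lim_{\ee \to 0} \PP \left[ d_T(\sigma^-) < \delta \right] = \frac{1}{2} \;,
\]
and these two events are disjoint.
\label{th:main}
\end{theorem}

For example, let $\Gamma$ consist of two unit circles whose centres are a distance $c$ apart.
If $0 < c < \sqrt{2}$, the two crescents separate.
If $\sqrt{2} < c < 2$, the lens and the outer boundary move as two disjoint curves.
If $c = \sqrt{2}$, each outcome has probability $\frac{1}{2}$.
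If $c = 2$, the discs merge, in agreement with \cite{SoYi04}.

Next suppose that a resolution $\tau$ is imposed in advance at a scale $\rho > 0$.
That is, we add to $E$ the disc of radius $\rho$ about $p_i$ if $\tau_i = +$, remove this disc if $\tau_i = -$,
and let $u_0$ be the signed distance to the new boundary.
The function $J$ in the next statement is defined in (\ref{eq:J}).
It is positive, continuous and strictly increasing.

\begin{theorem}
Suppose that no $\alpha_i$ equals $0$, $\frac{\pi}{2}$ or $\pi$, and let
$J_i = J \left( \tan \frac{1}{2} \min(\alpha_i, \pi - \alpha_i) \right)$.
Let $\ee, \rho \to 0$ with $\ee^2 \log\log(1/\rho) \to \lambda \in [0,\infty]$, where $\lambda \ne J_i$ for all $i$.
Then, for every $T$, $d_T(\sigma) \to 0$ in probability,
where $\sigma_i = \tau_i$ if $\lambda < J_i$, and $\sigma_i$ is given by (\ref{eq:rule}) if $\lambda > J_i$.
\label{th:threshold}
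\end{theorem}

\section{Wedges}
\label{sec:WEDGE}
\setcounter{equation}{0}

\subsection{The cost of reaching the vertex}

For $m \ge 0$, the solution of (\ref{eq:pde}) with initial value $x_2 - m |x_1|$ has the form $x_2 - f^h_m(x_1,t)$.
For smooth $h$, the function $f = f^h_m$ is the classical solution of
\begin{equation}
f_t = (\arctan f_x)_x - \dot{h} \sqrt{1 + f_x^2} \;, \qquad f(x,0) = m |x| \;.
\label{eq:graph}
\end{equation}
The wedge $x_2 \ge m |x_1|$ is acute when $m > 1$.
For every path, $f^h_m$ is $m$-Lipschitz in $x$, and by (P5) it is smallest at $x = 0$.
We write $w_m(h) = f^h_m(0,1)$ for the height of the tip at time $1$.
By scaling, (P3) and (P2), respectively,
\begin{equation}
\begin{gathered}
f^h_m(0,t) = \sqrt{t} \,w_m \big( h^{(t)} \big) \;, \qquad
|w_m(h+k) - w_m(h)| \le \sqrt{1+m^2} \,\|k\|_1 \;, \\
w_m(h + c \,{\rm id}) \le w_m(h) - c \;, \qquad c \ge 0 \;,
\end{gathered}
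\label{eq:w}
\end{equation}
where ${\rm id}(t) = t$. The cost of pushing the tip back to the vertex is
\begin{equation}
J(m) = \inf \left\{ I(h) : w_m(h) \le 0 \right\} .
\label{eq:J}
\end{equation}
The preference for acute angles comes from the following result, which is proved in Appendix \ref{sec:COST}.

\begin{lemma}
On $(0,\infty)$ the function $J$ is finite, positive, continuous and strictly increasing.
\label{le:J}
\end{lemma}

We use Schilder's theorem \cite{FrWe12}. For a set $A$ of paths on a bounded time interval, it states that
$\limsup \ee^2 \log \PP[\ee W \in A] \le -\inf_A I$ if $A$ is closed in the uniform norm,
and that $\liminf \ee^2 \log \PP[\ee W \in A] \ge -\inf_A I$ if $A$ is open.

Fix $\mu > 0$ and put $L = \sqrt{2 J(\mu)}$. Given $\eta > 0$, let $\cG(t_*,t_0)$ be the set of paths with
\begin{equation}
\|h\|_t < L \sqrt{t} \quad {\rm and} \quad f^h_\mu(0,t) > 2 \eta \sqrt{t} \;, \qquad {\rm for~all~} t \in [t_*,t_0] \;.
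\label{eq:good}
\end{equation}

\begin{lemma}
For any $J' < J(\mu)$ there is $\eta > 0$ such that, for all small $\ee$ and all $0 < t_* < t_0$,
\[
\PP \left[ \ee W \notin \cG(t_*,t_0) \right] \le \left( 1 + \log_2 \frac{t_0}{t_*} \right) {\rm e}^{-J'/\ee^2} \;.
\]
\label{le:good}
\end{lemma}

\begin{proof}
The complement of $\cG(\frac{1}{2},1)$ is closed.
If $h$ belongs to it, then for some $t \le 1$ the path $g = h^{(t)}$ satisfies $\|g\|_1 \ge L$ or $w_\mu(g) \le 2 \eta$.
In the first case $\sqrt{2 I(g)} \ge L$.
In the second case $w_\mu(g + 2 \eta \,{\rm id}) \le 0$, so $\sqrt{2 I(g)} \ge L - 2 \eta$.
Also $I(h) \ge I(g)$, both being taken over $[0,1]$.
Choose $\eta < L/2$ with $\frac{1}{2} (L - 2\eta)^2 > J'$ and apply Schilder's theorem.
By scaling, the same bound holds on each interval $[t/2,t]$, and we sum over dyadic intervals.
\end{proof}

\subsection{Persistence of a gap}

We now work near one crossing, which we place at the origin. Let $B_R$ be the disc of radius $R$ about it.
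Fix $0 < \mu < m$ and $R > 0$, and assume:
\begin{equation}
\mbox{$E(0) \cap B_{2R}$ lies within a distance $\rho \ge 0$ of $\{ |x_2| \ge m |x_1| \}$.}
\label{eq:H}
\end{equation}
Put $e(t) = \rho + \sqrt{2t} + \|h\|_t$. By (P4), as long as $e(t) < R/2$,
\begin{equation}
|x_2| \ge m |x_1| - (1+m) e(t) \;, \qquad {\rm for~} x \in E(t) \cap B_{3R/2} \;.
\label{eq:far}
\end{equation}
Similarly, for any slope $\nu \ge 0$,
\begin{equation}
\big| f^{\pm h}_\nu(x,t) - \nu |x| \big| \le (1+\nu) e(t) \;.
\label{eq:farf}
\end{equation}
If $h \in \cG(t_*,t_0)$ and $\rho^2 \le t_*$, then $e(t) \le (3+L) \sqrt{t}$ on $[t_*,t_0]$.
Since $\mu < m$, there is then a constant $c_0 > 0$, depending only on $\mu$, $m$ and $R$, such that for small $t_0$,
\begin{equation}
|x_2| - \mu |x_1| \ge c_0 \;, \qquad {\rm for~} x \in E(t) \cap \partial B_R {\rm ~and~} 0 \le t \le t_0 \;.
\label{eq:circle}
\end{equation}
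Define the strip $\Sigma(b) = \{ x \in \overline{B}_R : |x_2| \le b \}$ and the constant
\[
\Lambda = 1 + \left( \frac{3 (1+m)(3+L)}{\eta} \right)^2 .
\]
The next lemma says that a gap between the black sectors that survives from time $s$ to time $\Lambda s$ is still present at time $t_0$.

\begin{lemma}
Assume (\ref{eq:H}), and let $t_0$ be sufficiently small in terms of $\mu$, $m$ and $R$.
Let $h \in \cG(t_*,t_0)$, $\rho^2 \le t_* \le s \le t_0/\Lambda$ and $0 < b \le \sqrt{s}$.
Suppose that $\Sigma(b)$ is white at time $s$, and that $h(t) - h(s) < b$ for all $t \in [s,\Lambda s]$.
Then $\Sigma(\eta \sqrt{t_0})$ is white at time $t_0$.
\label{le:trap}
\end{lemma}

\begin{proof}
For $t \ge s$, the two functions
\[
v_1 = x_2 - b + h(t) - h(s) \;, \qquad
v_2 = x_2 - f^h_\mu(x_1,t) + 3(1+m) e(s) \;,
\]
are solutions of (\ref{eq:pde}).
Both are positive on the part of $E(s)$ in the closed upper half of $B_R$.
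For $v_1$ this is the hypothesis, and for $v_2$ it follows from (\ref{eq:far}) and (\ref{eq:farf}).
By (\ref{eq:circle}) and (\ref{eq:farf}), for $s \le t \le t_0$ both are positive on the part of $E(t)$ in the upper semicircle.

Let $\Delta$ be the horizontal diameter of $\overline{B}_R$.
Suppose that $E(t')$ misses $\Delta$ for all $t' \in [s,t]$.
Then (P1) applies in the upper half-disc and, by reflection, in the lower one.
It shows that $\Sigma(\phi(t))$ is white at time $t$, where
\[
\phi(t) = \max \left\{ b - h(t) + h(s) ,\; f^h_\mu(0,t) - 3(1+m) e(s) \right\} .
\]
The first term is positive on $[s,\Lambda s]$.
On $[\Lambda s,t_0]$ the second term is at least $2 \eta \sqrt{t} - \eta \sqrt{\Lambda s} \ge \eta \sqrt{t}$.
Thus $\phi$ has a positive minimum on $[s,t_0]$.

It remains to show that $E(t)$ never meets $\Delta$. If it does, let $t_1 > s$ be the first such time.
By (\ref{eq:far}), the end points of $\Delta$ have a fixed neighbourhood that is white up to time $t_0$.
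Together with the lower bound on $\phi$, this bounds the distance from $E(t)$ to $\Delta$ below, uniformly for $s \le t < t_1$.
Applying (P4) from a time just before $t_1$ shows that $\Delta$ is white at time $t_1$, which is a contradiction.
\end{proof}

\section{Acute angles}
\label{sec:ACUTE}
\setcounter{equation}{0}

When the black sectors are acute, a fluctuation that opens a gap between them is much more likely than one that closes it.
We therefore choose a range of scales so long that the first kind of fluctuation occurs, but so short that the second kind does not.
The initial set may depend on $\ee$, and $\rho = 0$ is regarded as the case $\lambda = \infty$.

\begin{lemma}
Assume (\ref{eq:H}) with $1 < \mu < m$, and suppose $\ee^2 \log\log(1/\rho) \to \lambda > J(1/\mu)$.
Then there is $\eta > 0$ such that, for every sufficiently small $t_0$,
the strip $\Sigma(\eta \sqrt{t_0})$ is white at time $t_0$ with probability tending to $1$.
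\label{le:acute}
\end{lemma}

\begin{proof}
{\em Constants.}
By Lemma \ref{le:J} we can choose $J_*$ and $J'$ with
\[
J(1/\mu) < J_* < J' < \min \{ J(\mu), \lambda \} \;.
\]
Take $\eta$ from Lemma \ref{le:good}.
By (\ref{eq:w}) and (\ref{eq:J}), there are $\beta \in (0,\frac{1}{2}]$ and a path $g$, constant after time $1$, such that
\begin{equation}
I(g) < J_* \;, \qquad w_{1/\mu}(-g) \le -4 \beta \;.
\label{eq:g}
\end{equation}
Choose $a \in (0,1)$ with $L \sqrt{a} + \|g\|_a \le \beta/4$, and set
\[
N = \big\lceil {\rm e}^{J_*/\ee^2} \big\rceil \;, \qquad s_j = t_0 (a/\Lambda)^j \;, \qquad t_* = a s_N \;.
\]
Then $\log(1/t_*) = O(N)$.
Since $J_* < \lambda$, we have $\rho \le t_*$ for small $\ee$.
Since $J_* < J'$, the path $h = \ee W$ belongs to $\cG(t_*,t_0)$ with probability tending to $1$.

{\em The path $g$ is followed on some scale.}
For $1 \le j \le N$, let $\cR_j$ be the event that
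\[
\left| \big( h^{(s_j)} - g \big)(t) - \big( h^{(s_j)} - g \big)(a) \right| < \frac{\beta}{4} \;, \qquad {\rm for~all~} t \in [a,\Lambda] \;.
\]
This event depends on the increments of $W$ over $[a s_j, \Lambda s_j]$, and these intervals do not overlap.
So the $\cR_j$ are independent, and by scaling they are equally likely.
Schilder's theorem and (\ref{eq:g}) give $N \,\PP[\cR_1] \to \infty$.
Hence some $\cR_j$ occurs with probability tending to $1$.
If $\cR_j$ occurs and $h \in \cG(t_*,t_0)$, then by the choice of $a$, with $s = s_j$,
\begin{equation}
\| h^{(s)} - g \|_\Lambda \le \frac{\beta}{2} \;.
\label{eq:follow}
\end{equation}

{\em A gap opens.}
We compare with an obtuse white wedge. The function
\[
v = f^{-h}_{1/\mu}(x_2,t) + 3 \rho + \delta - x_1 \;, \qquad \delta > 0 \;,
\]
solves (\ref{eq:pde}) with the path $h$.
It is positive on $E(0) \cap \overline{B}_R$ at time $0$, by (\ref{eq:far}).
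It is positive on $E(t) \cap \partial B_R$ for $t \le t_0$, by (\ref{eq:circle}) and (\ref{eq:farf}).
We apply (P1), repeat with $x_1$ replaced by $-x_1$, and let $\delta \to 0$. This gives
\begin{equation}
|x_1| \le f^{-h}_{1/\mu}(x_2,s) + 3 \rho \;, \qquad {\rm for~} x \in E(s) \cap \overline{B}_R \;.
\label{eq:white}
\end{equation}
By (\ref{eq:w}), (\ref{eq:g}) and (\ref{eq:follow}), we have $f^{-h}_{1/\mu}(0,s) < -3 \beta \sqrt{s}$.
For small $\ee$ we also have $3 \rho \le 3 t_* \le \beta \sqrt{s}$.
The function $f^{-h}_{1/\mu}(\cdot,s)$ is $1$-Lipschitz, so the right side of (\ref{eq:white}) is negative when $|x_2| \le b = 2 \beta \sqrt{s}$.
Thus $\Sigma(b)$ is white at time $s$.

Finally, $g$ is constant on $[1,\Lambda]$, so (\ref{eq:follow}) gives $h(t) - h(s) \le \beta \sqrt{s} < b$ on $[s,\Lambda s]$.
Lemma \ref{le:trap} completes the proof.
\end{proof}

With fewer scales available, a gap that is present initially is never closed. This holds for any angle.

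\begin{lemma}
Let $0 < \mu < m$, and suppose $E(0) \cap B_{2R} \subset \{ |x_2| \ge m |x_1| \} \setminus B_\rho$,
where $\rho \to 0$ and $\ee^2 \log\log(1/\rho) \to \lambda < J(\mu)$.
Then the conclusion of Lemma \ref{le:acute} holds.
\label{le:survive}
\end{lemma}

\begin{proof}
Assumption (\ref{eq:H}) holds with $0$ in place of $\rho$.
For some $c = c(m) > 0$, the points of $B_{2R}$ with $|x_2| \le 4 c \rho$ are initially white.
Put $s = t_* = c^2 \rho^2$ and $b = \sqrt{s}$.
With probability tending to $1$ we have $\|h\|_{\Lambda s} < b/2$.
In that case $\Sigma(b)$ is white at time $s$ by (P4), and $h(t) - h(s) < b$ on $[s,\Lambda s]$.
By Lemma \ref{le:good} with $\lambda < J' < J(\mu)$, we also have $h \in \cG(t_*,t_0)$ with probability tending to $1$.
Now apply Lemma \ref{le:trap}.
\end{proof}

\section{Right angles}
\label{sec:RIGHT}
\setcounter{equation}{0}

At a right angle the two costs are equal, and we argue by symmetry.
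Choose coordinates in which the black sectors are tangent to $\{ |x_2| \ge |x_1| \}$.
The blow-up of $\Gamma$ is the exact cross, with signed distance and solution
\[
v_0(x) = \frac{|x_2| - |x_1|}{\sqrt{2}} \;, \qquad v^h(\cdot,t) = S^h_t v_0 \;.
\]
It has the symmetry
\begin{equation}
v^{-h}(x_2,x_1,t) = -v^h(x_1,x_2,t) \;.
\label{eq:sym}
\end{equation}
We will shift the noise by deterministic paths $k$.
The Cameron--Martin formula and the Cauchy--Schwarz inequality give, for any event $A$,
\begin{equation}
\PP[\ee W + k \in A] \le \PP[\ee W \in A]^{1/2} \,{\rm e}^{I(k)/\ee^2} \;.
\label{eq:CM}
\end{equation}
Moreover, the total variation distance between the laws of $\ee W$ and $\ee W + k$ tends to $0$ if $I(k)/\ee^2 \to 0$.

Two lemmas are needed. The first rules out a tie at the vertex.
The second absorbs the curvature of $\Gamma$ into a small shift of the noise.
They are proved in Appendices \ref{sec:TIE} and \ref{sec:STRAIGHT}.

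\begin{lemma}
For all $\ee, t > 0$, $\PP[v^{\ee W}(0,t) = 0] = 0$.
\label{le:tie}
\end{lemma}

\begin{lemma}
There is a constant $C_1$, depending only on $\Gamma$, such that the following holds at every right-angled crossing, with $k(t) = C_1 t^{2/3}$.
If $s$ is sufficiently small and $\|h\|_t \le t^{2/5}$ for all $t \le s$, then
$v^{h+k}(x,s) \ge 0$ for all $x \in E(s)$ with $|x| \le s^{1/3}$.
\label{le:straight}
\end{lemma}

For small $R$, assumption (\ref{eq:H}) holds at each right-angled crossing with $m = \frac{1}{2}$ and $\rho = 0$.
We take $\mu = \frac{1}{4}$ and $J' = \frac{1}{2} J(\mu)$. This fixes $\eta$ and $\Lambda$.

\begin{lemma}
For every sufficiently small $t_0$, the probability that $\Sigma(\eta \sqrt{t_0})$ is white at time $t_0$
at all right-angled crossings simultaneously has lower limit at least $\frac{1}{2}$ as $\ee \to 0$.
\label{le:right}
\end{lemma}

\begin{proof}
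{\em The exact cross makes a choice.}
Let $h = \ee W$, fix $M > 0$, and write $b_s = M \ee \sqrt{s}$.
Call a time $s$ {\em white} if $v^h(\cdot,s) < 0$ on $\{ |x_2| \le b_s \}$,
and {\em black} if $v^h(\cdot,s) > 0$ on $\{ |x_1| \le b_s \}$. No time is both.
We claim that, given the path up to time $s/2$, the time $s$ is white or black with conditional probability at least
$p = \frac{1}{4} {\rm e}^{-2 M^2}$.

By Lemma \ref{le:tie}, almost surely one of the events $v^h(0,s) < 0$ and $v^h(0,s) > 0$ has conditional probability at least $\frac{1}{2}$.
By (\ref{eq:sym}) it suffices to treat the first.
Let $\psi$ vanish on $[0,s/2]$ and increase linearly to $b_s$ on $[s/2,s]$, so that $I(\psi) = M^2 \ee^2$.
Apply (\ref{eq:CM}) to the increments after time $s/2$, with the shift $-\psi$.
It shows that $v^{h+\psi}(0,s) < 0$ with conditional probability at least $p$.
On this event, (P2) and (P5) give, for $|x_2| \le b_s$,
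\[
v^h(x_1,x_2,s) \le v^{h+\psi}(x_1,0,s) \le v^{h+\psi}(0,0,s) < 0 \;.
\]
This proves the claim.

Now fix $N$ and consider the times $2^{-j} \ee^9$, for $1 \le j \le N$.
With probability at least $1 - (1-p)^N$, one of them is white or black.
By (\ref{eq:sym}), the earliest such time is equally likely to have either colour.
Let $\cA$ be the set of paths for which this earliest time $s$ exists, is white,
and satisfies $h(t) - h(s) < b_s$ for all $t \in [s,\Lambda s]$.
By the Markov property,
\begin{equation}
\PP[h \in \cA] \ge \frac{1}{2} \left( 1 - (1-p)^N \right) \PP \Big[ \max_{[0,\Lambda]} W < M \Big] \;.
\label{eq:A}
\end{equation}
The right side does not depend on $\ee$.
It can be made arbitrarily close to $\frac{1}{2}$ by taking first $M$ and then $N$ large.

{\em The curve makes the same choice.}
Let $k$ be as in Lemma \ref{le:straight}.
The set $\cA$ depends only on the path over $[0,\Lambda \ee^9]$, and on this interval $I(k) = O(\ee^3)$.
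Hence $\PP[h + k \in \cA] = \PP[h \in \cA] + o(1)$.
Put $t_* = 2^{-N} \ee^9$.
With probability tending to $1$, we have $h \in \cG(t_*,t_0)$, by Lemma \ref{le:good}, and $\|h\|_t \le t^{2/5}$ for all $t \le \ee^9$.

Suppose that these two events occur and that $h + k \in \cA$, with white time $s$.
Consider any right-angled crossing.
By Lemma \ref{le:straight}, the points of $\Sigma(b_s)$ with $|x| \le s^{1/3}$ are white for $u$ at time $s$.
Its other points are white by (\ref{eq:far}), because $b_s$ and $e(s)$ are $O(\sqrt{s})$.
Since $k$ is increasing, $h(t) - h(s) < b_s$ on $[s,\Lambda s]$.
Also $b_s \le \sqrt{s}$ for small $\ee$, so Lemma \ref{le:trap} applies.
The events used do not depend on the crossing, and the result follows from (\ref{eq:A}).
\end{proof}

\section{The limiting flow}
\label{sec:LIMIT}
\setcounter{equation}{0}

We now prove Theorems \ref{th:main} and \ref{th:threshold}.
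Lemmas \ref{le:acute}, \ref{le:survive} and \ref{le:right} are local.
They also hold with the colours exchanged, because $-W$ is a Brownian motion.

Consider a crossing at which the sectors of one colour have angle $\alpha < \pi$.
Take their bisector as the $x_2$-axis and let $m_0 = \cot \frac{\alpha}{2}$.
For any $m < m_0$ these sectors lie in $\{ |x_2| \ge m |x_1| \}$ near the crossing.
We choose $R$ accordingly, and take the arcs $\gamma_i$ short enough to lie in $B_{R/2}$.

For Theorem \ref{th:main} we have $\rho = 0$.
At a crossing that is not right-angled, we apply Lemma \ref{le:acute} to the colour with $m_0 > 1$.
At the other crossings we apply Lemma \ref{le:right}, once for each colour.

For Theorem \ref{th:threshold}, suppose first that $\lambda > J_i$.
The acute colour has $J(1/m_0) = J_i$, so by continuity of $J$ we can choose $1 < \mu < m < m_0$ with $J(1/\mu) < \lambda$.
Then Lemma \ref{le:acute} applies.
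Suppose instead that $\lambda < J_i$.
The colour that is separated by $\tau_i$ has $J(m_0) \ge J_i$, so we can choose $\mu < m < m_0$ with $J(\mu) > \lambda$.
Then Lemma \ref{le:survive} applies.

Let $\sigma$ be a resolution named in one of the theorems, and fix a neighbourhood $U$ as in \S\ref{sec:CURVE}.
If $t_0$ is small, then by (P4), with probability tending to $1$, all points in a neighbourhood of $\R^2 \setminus U$ keep their colour up to time $t_0$.
Combining this with the lemmas, we obtain $\theta > 0$, independent of $\ee$, for which the following event occurs:
\begin{equation}
\begin{array}{c}
\mbox{at time $t_0$ the closed $\theta$-neighbourhood of $K^+$ is black,} \\
\mbox{and the closed $\theta$-neighbourhood of $K^-$ is white.}
\end{array}
\label{eq:event}
\end{equation}
Its probability tends to $1$ if there are no right angles.
Otherwise its probability has lower limit at least $\frac{1}{2}$, for each of $\sigma^+$ and $\sigma^-$.

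As in Appendix \ref{sec:RESOLVED}, choose admissible domains $D_- \subset D_+$
such that $D_-$ lies within $\theta/2$ of $K^+$, and the complement of $D_+$ lies within $\theta/2$ of $K^-$.
With probability tending to $1$, $|h(t) - h(t_0)| \le \theta/4$ for $t_0 \le t \le T$.
Suppose that this and (\ref{eq:event}) hold.
Take a Lipschitz function $\varphi \ge 0$ that equals a positive constant on $D_-$ and vanishes outside the $\theta/4$-neighbourhood of $D_-$.
If the constant is small, then $\varphi \oplus \frac{\theta}{4} \le \max(u(\cdot,t_0),0)$.
By (P2), $S^0_{t-t_0} \varphi \le \max(u(\cdot,t),0)$, and the left side is positive on $D_-(t-t_0)$.
The same argument applies to the other colour, so
\[
D_-(t-t_0) \subset \{ u(\cdot,t) > 0 \} \subset \{ u(\cdot,t) \ge 0 \} \subset D_+(t-t_0) \;, \qquad t_0 \le t \le T \;.
\]
For $t \le t_0$ the colours have not changed outside $U$. Hence, by Lemma \ref{le:resolved},
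\[
d_T(\sigma) \le 2 |U| + 2 \sup \left\{ |F^\sigma(t) \triangle F^\sigma(t')| : t,t' \le T ,\, |t - t'| \le t_0 \right\} .
\]
The right side is as small as we please if $U$ is thin and $t_0$ is small.

This proves Theorem \ref{th:threshold} and the first part of Theorem \ref{th:main}.
If there is a right angle, then $F^{\sigma^+}$ and $F^{\sigma^-}$ differ by (\ref{eq:area}).
The events $d_T(\sigma^+) < \delta$ and $d_T(\sigma^-) < \delta$ are therefore disjoint for small $\delta$.
Each has probability with lower limit at least $\frac{1}{2}$, so both probabilities tend to $\frac{1}{2}$. \hfill $\Box$

\section{Conclusions}
\label{sec:CONC}
\setcounter{equation}{0}

We have determined the zero-noise limit of motion by curvature from any planar curve whose singularities are finitely many double points.
The limit is always one of the resolved flows.
In particular the noise never preserves a crossing, although the classical flow of the immersed curve does.
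Each crossing that is not right-angled is resolved according to its own angle.
So a curve with an acute black corner at one crossing and an acute white corner at another has a limit that is neither the innermost nor the outermost flow.

At the two-fold of \cite{Si13} the limiting probability can take any value in $(0,1)$.
At a crossing it takes only the values $0$, $\frac{1}{2}$ and $1$, and it jumps as the angle passes through $\frac{\pi}{2}$.
The reason is that the choice is made not once, but again and again on successive scales.
Theorem \ref{th:threshold} shows how many scales are needed.
If a transversal crossing that is not right-angled is smoothed at a scale $\rho$ that is a power of $\ee$, or even exponentially small in $1/\ee$,
then $\lambda = 0$ and the smoothing decides the outcome.
The rule (\ref{eq:rule}) is therefore unlikely to be seen in a direct simulation with very weak noise.

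Several questions are not answered here.
We have not computed $J$, or treated the borderline case $\lambda = J_i$.
Where three or more branches meet there are more than two stable reconnections, and a single comparison of costs does not suffice.
In higher dimensions the area argument of Appendix \ref{sec:RESOLVED} is unavailable, and the barriers must follow a curved set of double points.

\appendix

\section{Derivation of (P1)--(P5)}
\label{sec:FACTS}
\setcounter{equation}{0}

For (P1), by compactness there is $\delta > 0$ such that $u \ge -\delta$ implies $v \ge \delta$ on the parabolic boundary.
Let $\Theta(r) = \min(\max(r,0),\delta)$.
Then $\Theta(u + \delta) \le \Theta(v)$ on the parabolic boundary, and hence throughout.
So $u \ge 0$ implies $v \ge \delta$.

For (P2), first let $h$ and $k$ be smooth, and suppose $r(t) = r + k(t) > 0$.
Let $\varphi$ touch $u(\cdot,t) \oplus r(t)$ from above at $(x,t)$,
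and let the maximum be attained at $y = x + r(t) \xi$, where $|\xi| \le 1$.
Then $(y',t') \mapsto \varphi(y' - r(t') \xi, t')$ touches $u$ from above at $(y,t)$.
Moreover $\varphi(\cdot,t)$, restricted to the closed disc of radius $r(t)$ about $y$, has a local minimum at $x$.
This gives $\xi \cdot D\varphi = |D\varphi|$.
Hence $u \oplus r(t)$ is a subsolution for the path $h + k$, and (P2) follows by comparison.
Letting $r \downarrow \|k\|_t$ gives (P3) for smooth paths.
In particular the limit that defines $S^h_t$ exists, and (P2) and (P3) extend to all paths.

For (P4), the solution with $h = 0$ and initial value $|y-x|$ is $\sqrt{|y-x|^2 + 2t}$.
If $u(\cdot,s) \le c$ on the disc of radius $r$ about $x$, then $u(y,s) \le c + {\rm Lip}(u_0) \max(|y-x| - r,0)$.
Comparison, relabelling and (P3) give $u(x,t) \le c$ when $r$ is the stated radius. The lower bound is symmetric.

For (P5), let $a > 0$ and compare $u(x_1,x_2,t)$ with $u(2a - x_1,x_2,t)$ in the half-plane $x_1 > a$.
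They are ordered initially and agree on $x_1 = a$. Now put $x_1 = 2a$.

\section{Proof of Lemma \ref{le:resolved}}
\label{sec:RESOLVED}
\setcounter{equation}{0}

The complement of $K^+ \cup K^-$ is $U$ cut along the arcs $\gamma_i$.
It is a finite union of disjoint open annuli, each with $K^+$ on one side and $K^-$ on the other.
Given a compact subset $C$ of this complement, choose in each annulus two disjoint, smooth, non-contractible, simple closed curves
that enclose between them the part of $C$ in that annulus.
The curves nearer to $K^+$ bound an admissible domain $D_-$, and the others bound an admissible domain $D_+ \supset D_-$.

By \cite{GaHa86,Gr87}, each curve remains smooth and embedded, and its enclosed area decreases at the rate $2\pi$, until it shrinks to a point.
Disjoint curves remain disjoint.
So the area between two paired curves is constant until the inner one vanishes, and decreases afterwards.
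Therefore $|D_+(t) \setminus D_-(t)| \le |U|$ for all $t$.

Given any two admissible domains, let $C$ be the union of their boundaries.
Both domains then lie between $D_-$ and $D_+$, and by comparison they continue to do so.
Their evolutions thus differ by an area of at most $|U|$.
A domain that is admissible for a thinner neighbourhood is admissible for $U$.
Hence, as $U$ shrinks to $\Gamma$, the evolutions are Cauchy in $L^1$, uniformly in $t$.
Their limit $F^\sigma$ is continuous and satisfies the stated bound.

Finally, $D_-$ is obtained topologically from a regular neighbourhood of $E$ by cutting one band for each $i$ with $\sigma_i = -$.
Each cut raises the Euler characteristic by one.
The areas enclosed by the boundary curves of $D_-$ are bounded below as $U$ shrinks.
So for a fixed short time no curve vanishes, and the area of $D_-(t)$ decreases at the rate $2 \pi \chi(D_-)$. This gives (\ref{eq:area}).

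\section{Proof of Lemma \ref{le:J}}
\label{sec:COST}
\setcounter{equation}{0}

The main step is to show that
\begin{equation}
w_m(h) > w_{m'}(h) \;, \qquad {\rm if~} m > m' \ge 0 {\rm ~and~} I(h) < \infty \;.
\label{eq:strict}
\end{equation}
Since $\dot{h}$ is only square integrable, we use a logarithmic estimate of the type introduced by Nash \cite{Na58}.

First let $h$ be smooth. By (\ref{eq:graph}), the difference $q = f^h_m - f^h_{m'} \ge 0$ satisfies
\[
q_t = (A q_x)_x + B q_x \;, \qquad \frac{1}{1+m^2} = A_0 \le A \le 1 \;, \qquad |B| \le |\dot{h}| \;.
\]
For $0 < \delta \le 1$, the function $\ell = \log(q + \delta)$ satisfies $\ell_t = (A \ell_x)_x + A \ell_x^2 + B \ell_x$.
Integrating by parts gives
\begin{align*}
\frac{d}{dt} \int \ell \,{\rm e}^{-|x|} \,dx
&\ge \int \left( A_0 \ell_x^2 - (1 + |\dot{h}|) |\ell_x| \right) {\rm e}^{-|x|} \,dx \\
&\ge \frac{A_0}{2} \int \ell_x^2 \,{\rm e}^{-|x|} \,dx - \frac{(1 + |\dot{h}|)^2}{A_0} \;.
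\end{align*}
In what follows, constants depend only on $m$, $m'$ and an upper bound for $I(h)$.
We have $q(x,0) = (m-m') |x|$, and $|q - (m-m')|x|| \le C$ for $t \le 1$ by (\ref{eq:farf}).
So $\int \ell \,{\rm e}^{-|x|} \,dx$ is bounded below at $t = 0$ and above at $t = 1$, uniformly in $\delta$. Therefore
\[
\int_0^1 \int \ell_x^2 \,{\rm e}^{-|x|} \,dx \,dt \le C \;.
\]
There is also a constant $X$ such that $q \ge 1$ for $|x| \ge X$ and $t \le 1$.
Write $q_*(t) = \min_x q(x,t)$, and let $\log^-$ denote the negative part of the logarithm.
Then $\log^-(q_* + \delta) \le \int_{-X}^X |\ell_x| \,dx$, and so
\begin{equation}
\int_0^1 \left( \log^-(q_*(t) + \delta) \right)^2 dt \le C \;.
\label{eq:log}
\end{equation}
By (P3) and smooth approximation, (\ref{eq:log}) holds whenever $I(h) < \infty$.
Letting $\delta \to 0$ shows that $q_*(t) > 0$ for almost every $t \in (0,1)$.
By comparison $q_*$ is nondecreasing, so $q_*(1) > 0$. This proves (\ref{eq:strict}).

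By (\ref{eq:w}), $J(m)$ is finite.
The infimum in (\ref{eq:J}) is attained, because the sublevel sets of $I$ are compact and $w_m$ is continuous.
Let $h$ be a minimiser for $m > 0$.
By (\ref{eq:strict}), $w_m(0) > w_0(0) = 0$, so $h \ne 0$ and $J(m) > 0$.
If $m' < m$, then $w_{m'}(h) < 0$ by (\ref{eq:strict}).
Hence $w_{m'}(ch) < 0$ for some $c \in (0,1)$, and $J(m') < J(m)$.

For smooth $h$, the value $w_m(h)$ is continuous in $m$, by the stability and uniqueness of viscosity solutions.
By (\ref{eq:w}) it is then jointly continuous in $m$ and $h$.
Let $m_j \to m$. Any limit point of minimisers for $m_j$ satisfies $w_m \le 0$, so $J(m) \le \liminf J(m_j)$.
Conversely, if $h$ is a minimiser for $m$ and $c > 0$, then $w_{m_j}(h + c \,{\rm id}) < 0$ for large $j$.
Letting $c \to 0$ gives $\limsup J(m_j) \le J(m)$.

\section{Proof of Lemma \ref{le:tie}}
\label{sec:TIE}
\setcounter{equation}{0}

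The argument uses a shift of fixed cost that is available on every scale, in the spirit of Aizenman and Wehr \cite{AiWe90}.
By scaling we may take $t = 1$. Let $\cZ = \{ h : v^h(0,1) = 0 \}$.
For $0 < s < 1$, let $k_s(t) = 10 \min(t,s)/\sqrt{s}$, so that $I(k_s) = 50$.

Suppose $\|h\|_s \le \sqrt{s}$. Then $|v^h(\cdot,s) - v_0| \le 3 \sqrt{s}$ by (P4).
Since $v_0 \oplus r \ge v_0 + r/\sqrt{2}$, (P2) gives
\[
v^{h+k_s}(\cdot,s) \ge v_0 + \frac{10}{\sqrt{2}} \sqrt{s} - 3 \sqrt{s} \ge v^h(\cdot,s) + \sqrt{s} \;.
\]
After time $s$ the two paths have the same increments, so the inequality between the two solutions persists.
Hence $h$ and $h + k_s$ do not both belong to $\cZ$.

Now let $h = \ee W$ and $\delta > 0$.
There are $s \in (0,1)$ and a set $\cZ'$, depending only on the increments after time $s$, such that $\PP[h \in \cZ \triangle \cZ'] \le \delta$.
The event $\|h\|_s \le \sqrt{s}$ is independent of the event $h \in \cZ'$, and its probability $p_0 > 0$ does not depend on $s$.
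If both events occur, then $h$ and $h + k_s$ both lie in $\cZ'$, so one of them lies in $\cZ' \setminus \cZ$.
By (\ref{eq:CM}),
\[
p_0 \,\PP[h \in \cZ'] \le \delta + \sqrt{\delta} \,{\rm e}^{50/\ee^2} \;.
\]
Letting $\delta \to 0$ gives $\PP[h \in \cZ] = 0$.

\section{Proof of Lemma \ref{le:straight}}
\label{sec:STRAIGHT}
\setcounter{equation}{0}

A circle of initial radius $r$ moves according to $r(t) = r + h(t) - \int_0^t dt'/r(t')$.
Suppose $\|h\|_t + 2t/r \le r/2$. Then $r(t') \ge r/2$ up to time $t$.
By comparison, if an open disc of radius $r$ is initially black, the concentric open disc of radius $r + h(t) - 2t/r$ is black at time $t$.
The same holds for white, with $-h$ in place of $h$.

Let $t \le s$ and $\ell = t^{1/3}$.
Since $\Gamma$ is $C^2$, there is a constant $C$ such that $u_0$ and $v_0$ have the same sign at all points of $B_{3\ell}$ where $|v_0| \ge C \ell^2$.
We take $C_1 = C + 41$, and first show that
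\begin{equation}
v^{h+k}(x,t) < 0 \;\; \Longrightarrow \;\; u(x,t) < 0 \;, \qquad {\rm for~} \ell \le |x| \le 2 \ell \;.
\label{eq:lateral}
\end{equation}
Note that $\sqrt{2t} + \|h\|_t + k(t) = o(\ell)$ as $t \to 0$. Let $d = v_0(x)$.
If $|d| \ge \ell/100$, then by (P4) both solutions keep their common initial sign at $x$.

Otherwise write $x = x' + d \nu$, where $x'$ is the nearest point of the cross and $\nu$ is the unit normal pointing into black.
Let $r = \ell/10$, so that $2t/r = 20 \ell^2$.
The open disc of radius $r$ about $x' + r \nu$ is black for $v_0$, and its centre is a distance $r - d$ from $x$.
Thus $v^{h+k}(x,t) < 0$ implies
\[
d + h(t) \le 20 \ell^2 - k(t) = -(C + 21) \ell^2 \;.
\]
The open disc of radius $r$ about $x' - (r + C \ell^2) \nu$ is white for $u_0$.
The distance from its centre to $x$ is $r + C \ell^2 + d$, which is less than $r - h(t) - 20 \ell^2$.
Hence $u(x,t) < 0$, and (\ref{eq:lateral}) is proved.

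Now let $\delta > 0$ and $t_j = 2^{-j} s$. Consider the statement that
$u \ge 0$ implies $v^{h+k} + \delta > 0$ on the disc $|x| \le t_j^{1/3}$ at time $t_j$.
It holds for large $j$, because $v^{h+k}$ is continuous and $v_0(0) = 0$.
Suppose it holds for $j+1$.
Together with (\ref{eq:lateral}), it gives the same implication on the parabolic boundary of $B_{t_j^{1/3}} \times (t_{j+1},t_j]$.
Here the two solutions have different paths, so (P1) does not apply directly.
However, $k$ is increasing, so $v^{h+k}(\cdot,t) \ge S^{h(t_{j+1} + \cdot) - h(t_{j+1})}_{t - t_{j+1}} v^{h+k}(\cdot,t_{j+1})$,
and more precisely $v^{h+k}$ is a supersolution for the path $h$.
Indeed, for smooth approximations of $h$ it satisfies (\ref{eq:pde}) with the additional nonnegative term $\dot{k} |Dv|$.
The derivation of (P1) uses only that $u$ is a subsolution and $v$ is a supersolution, and it is stable under these approximations.
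The statement therefore holds for $j$.
By induction it holds for $j = 0$, and letting $\delta \to 0$ completes the proof.

\end{document}
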